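\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\def\bbR{\mathbb R}
\def\A{\mathcal A}
\def\T{\mathcal T}
\def\N{\mathscr N}
\def\e{\mathsf e}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\hJ{\widehat J}
\def\av#1{\langle #1\rangle}

\begin{document}

\title[Two weight inequalities for Riesz transforms]{Two weight strong and weak type inequalities for the multilinear Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B25}
\keywords{Multilinear Riesz transform; two weight inequality; testing condition.}

\begin{abstract}
We determine when the $m$-linear Riesz transform $\mathcal R_\alpha$, $0\le\alpha<mn$, is bounded from $L^{p_1}(\sigma_1)\times\dots\times L^{p_m}(\sigma_m)$ to $L^q(w)$ or to $L^{q,\infty}(w)$. The dimension, the exponents $1<p_1,\dots,p_m,q<\infty$ and the locally finite measures are arbitrary. The answer consists of quadratic testing on cubes and a Poisson type condition whose kernel vanishes when two of the variables meet. This vanishing is essential: the direct analogue of the quadratic Muckenhoupt condition is not necessary for the bilinear Riesz transform. The same conditions are sufficient for every smooth multilinear singular integral.
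\end{abstract}
\maketitle

\section{Introduction and Main Results}

Throughout, weights are locally finite positive Borel measures on $\bbR^n$. They need not be doubling and they may share point masses. Fix $m\ge1$ and $0\le\alpha<mn$, and put
\[
d=mn-\alpha,\qquad \rho(\bx)=\Big(\sum_{l=1}^m|x_0-x_l|^2\Big)^{1/2}\simeq\max_{i,j}|x_i-x_j|,
\]
where $\bx=(x_0,\dots,x_m)$. The $m$-linear Riesz transform is the vector
\[
\mathcal R_\alpha(f_1\sigma_1,\dots,f_m\sigma_m)(x_0)=\int\frac{(x_0-x_1,\dots,x_0-x_m)}{\rho(\bx)^{d+1}}\prod_{l=1}^mf_l(x_l)\,d\sigma_l(x_l).
\]
Replacing the kernel by its length gives the multilinear fractional integral $\mathcal I_\alpha$, and $\mathcal R_0$ is the model multilinear Calder\'on--Zygmund operator. Our subject is the pair of inequalities
\begin{align}
\|\mathcal R_\alpha(f_1\sigma_1,\dots,f_m\sigma_m)\|_{L^q(w)}&\le C\prod_{l=1}^m\|f_l\|_{L^{p_l}(\sigma_l)},\label{eq:strong}\\
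\|\mathcal R_\alpha(f_1\sigma_1,\dots,f_m\sigma_m)\|_{L^{q,\infty}(w)}&\le C\prod_{l=1}^m\|f_l\|_{L^{p_l}(\sigma_l)},\label{eq:weak}
\end{align}
understood uniformly over smooth truncations.

For linear operators, testing conditions go back to Sawyer's work on maximal functions and fractional integrals \cite{S1,S2}. The corresponding problem of Nazarov, Treil and Volberg for singular integrals \cite{V} was solved for the Hilbert transform on $L^2$ in \cite{LSSU,L,H2}. The known results for Riesz transforms in higher dimensions assume an energy condition or restrict the measures; see \cite{LW,ASU} and, for one measure carried by a curve, the recent paper \cite{LSSW}. Away from $L^2$, Vuorinen \cite{Vu} and Hyt\"onen and Vuorinen \cite{HV} introduced quadratic testing and quadratic Muckenhoupt conditions. Sawyer and Wick showed that conditions of this kind characterize the inequality for Riesz transforms when both measures are doubling \cite{SW}.

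For multilinear operators, Li and Sun \cite{LS} characterized the strong and weak type inequalities for the bilinear $\mathcal I_\alpha$ when $q\ge p_1,p_2$ and $p_1+p_2\ge p_1p_2$. Tanaka \cite{Ta} and H\"anninen, Hyt\"onen and Li \cite{HHL} removed these restrictions on the exponents. All three papers depend on the positivity of the kernel. For singular kernels there is an unweighted $T1$ theorem \cite{GT,LMOV} and a one weight theory \cite{LOPTT}, but we know of no published characterization for general measures. We give one here.

We work with any real kernel $K$ that is smooth where $\rho>0$ and satisfies
\begin{equation}\label{eq:kernel}
|\nabla^sK(\bx)|\le C_s\,\rho(\bx)^{-d-s},\qquad s=0,1,2,\dots
\end{equation}
Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The truncations $K_\delta=K\chi(\rho/\delta)(1-\chi(\delta\rho))$ satisfy \eqref{eq:kernel} uniformly in $\delta>0$. Put $\sigma_0=w$, $p_0=q'$ and
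\[
\Lambda(f_0,\dots,f_m)=\int K_\delta(\bx)\prod_{i=0}^mf_i(x_i)\,d\sigma_i(x_i).
\]
Let $T_i$ be the operator obtained by integrating in all variables except $x_i$. Let $X_l=L^{p_l}(\sigma_l)$ for $1\le l\le m$, and let
\[
X_0=L^{q'}(w)\ \text{ for the strong type},\qquad X_0=L^{q',1}(w)\ \text{ for the weak type}.
\]
We write $\|\cdot\|_i$ for the norm of $X_i$ and $X_i'$ for the associate space. For a family of functions, and for a sequence $a$ indexed by cubes, set
\[
\|(f_\nu)\|_i=\Big\|\Big(\sum_\nu|f_\nu|^2\Big)^{1/2}\Big\|_i,\qquad \|a\|_i=\|(a(Q)1_Q)_Q\|_i .
\]
Cubes are half open and parallel to the axes, and $\ell_Q$ is the side length of $Q$. In the following definitions all families are finite, all functions are bounded and compactly supported, and the bounds are uniform in $\delta$.

The \emph{norm} $\N$ is the least constant with $|\Lambda(f_0,\dots,f_m)|\le\N\prod_i\|f_i\|_i$. The \emph{testing constant} $\T$ is the least constant such that, for every $i$,
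\begin{equation}\label{eq:test}
\Big\|\Big(\sum_{(Q_l)_{l\ne i}}\big|T_i\big((a_l(Q_l)1_{Q_l})_{l\ne i}\big)\big|^2\,1_{\bigcap_l5Q_l}\Big)^{1/2}\Big\|_{X_i'}\le\T\prod_{l\ne i}\|a_l\|_l .
\end{equation}
The \emph{Poisson constant} $\A$ is the least constant such that
\begin{equation}\label{eq:A}
\begin{split}
\sum_\nu\int\frac{|x_i-x_j|}{(\ell_{Q_\nu}+\rho(\bx))^{d+1}}\,g_\nu(x_i)f_\nu(x_j)&\prod_{l\ne i,j}U_l(x_l)\,d\sigma_0\cdots d\sigma_m\\
&\le\A\,\|(g_\nu)\|_i\|(f_\nu)\|_j\prod_{l\ne i,j}\|U_l\|_l
\end{split}
\end{equation}
for all $i\ne j$, all cubes $Q_\nu$, and all nonnegative $g_\nu,f_\nu,U_l$ with $f_\nu$ supported in $Q_\nu$. This condition involves no cancellation and does not depend on $K$.

\begin{Theorem}\label{thm:main}
Let $1<p_1,\dots,p_m,q<\infty$ and let $w,\sigma_1,\dots,\sigma_m$ be weights. Each of \eqref{eq:strong} and \eqref{eq:weak} holds if and only if, for the corresponding space $X_0$, the constant $\A$ and the testing constants of the components of $\mathcal R_\alpha$ are finite. Taking maxima over the components, we have
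\[
\N\simeq\T+\A .
\]
For every kernel satisfying \eqref{eq:kernel}, and for both choices of $X_0$, we have $\T\lesssim\N\lesssim\T+\A$.
\end{Theorem}

Implied constants depend only on $n,m,\alpha,\chi$, the exponents and finitely many $C_s$. For the strong type with $p_1,\dots,p_m\le2\le q$, Minkowski's inequality shows that it is enough to check \eqref{eq:test} and \eqref{eq:A} for sums with one term. In particular the testing is then of Sawyer's scalar kind. Our method uses duality and says nothing about $q\le1$.

Writing $\ell_{Q_\nu}$ in place of $|x_i-x_j|$ in \eqref{eq:A} gives the direct analogue of the quadratic Muckenhoupt--Poisson condition of \cite{HV}. That condition cannot characterize the multilinear Riesz transform.

\begin{Proposition}\label{prop:example}
Let $n=1$, $m=2$, $\alpha=0$, $p_1=p_2=3$ and $q=3/2$. There are weights, no two of which share a point mass, such that \eqref{eq:strong} holds but \eqref{eq:A} fails when $|x_i-x_j|$ is replaced by $\ell_{Q_\nu}$.
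\end{Proposition}

The factor $|x_i-x_j|$ is also a main source of difficulty. It is exactly what one derivative of the kernel provides, so there is no decay to spare at scales where a measure concentrates near a point. We handle such scales by counting time according to the loss of mass. In place of an energy condition we use a finite dimensional stopping argument (Proposition~\ref{prop:finite}), applied to the Taylor polynomials of the far part of the operator. We borrow random grids from \cite{NTV,H1} and quadratic conditions from \cite{Vu,HV}. Polynomial approximation of smooth kernels is used for doubling measures in \cite{ASU,SW}, and the restriction to cubes with a doubling property is in the spirit of \cite{HLS}.

Section~\ref{sec:pre} reduces the upper bound to a dyadic estimate and draws the consequences of \eqref{eq:A}. Section~\ref{sec:suff} proves the dyadic estimate. Section~\ref{sec:nec} proves the lower bounds and Proposition~\ref{prop:example}.

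\section{Preliminaries}\label{sec:pre}

\subsection{Reduction to a dyadic estimate}
In a dyadic grid, $Q^{(s)}$ denotes the ancestor of $Q$ with side $2^s\ell_Q$, and $c_Q$ is the center of $Q$. For $f\in X_i$, the averages $\av f_Q$, the conditional expectations $E_kf$ on cubes of side $2^{-k}$, the martingale differences $\Delta_Qf$ and the dyadic maximal function $Mf$ are all taken with respect to $\sigma_i$. Averages over null cubes are zero.

Fix $1<p_*<\min(2,p_0,\dots,p_m)$. If every dyadic cube belongs to a bounded number of the collections $\mathcal J_\nu$, and $\epsilon_\nu$ are independent random signs, then
\begin{gather}
\Big\|\Big(\sum_{Q\in\mathcal J_\nu}\pm\Delta_Qf\Big)_\nu\Big\|_i\lesssim\|f\|_i,\label{eq:burk}\\
\big\|\big((M|f_\nu|^{p_*})^{1/p_*}\big)_\nu\big\|_i\lesssim\|(f_\nu)\|_i,\label{eq:doob}\\
\Big(\mathbb E\Big\|\sum_\nu\epsilon_\nu f_\nu\Big\|_i^2\Big)^{1/2}\lesssim\|(f_\nu)\|_i.\label{eq:khin}
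\end{gather}
In $L^p$ these are the inequalities of Burkholder, of Doob in vector-valued form, and of Khintchine, with constants independent of the measure \cite{HNVW}. The case of $L^{q',1}$ follows by real interpolation.

We choose the parameters
\[
\eta=\tfrac16,\quad\beta=(d+2)p_*',\quad\beta_1=\beta+d+2,\quad\kappa=\lceil2\beta_1\rceil+1,\quad\varepsilon=\frac{\eta}{\kappa+d},
\]
and a large integer $r$. A dyadic cube $J$ is \emph{good} if
\begin{equation}\label{eq:good}
\operatorname{dist}(J,R^c)\ge\ell_J^{\varepsilon}\ell_R^{1-\varepsilon}\qquad\text{for every dyadic }R\supset J^{(r)} .
\end{equation}
Write $T=T_0$. We also apply $T$ to functions $\Phi(\by)$ of $\by=(y_1,\dots,y_m)$ that are not tensor products.

\begin{Theorem}\label{thm:dyadic}
Let $Q_0$ be a dyadic cube. Let $g\in X_0$ and $f_l\in X_l$ have norm at most one, be supported in $Q_0$, and be constant on the cubes of some generation. Put $g_J=\Delta_Jg$ and $\xi_J(\phi)=\int\phi\,g_J\,dw$. For $\ell_J=2^{-k}$ let $u_{l,J}$ be $E_kf_l$ or $E_{k+1}f_l$, the choice depending only on $l$. Then
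\[
\sum_{J\subset Q_0\ \mathrm{good}}|\xi_J(T(u_{1,J},\dots,u_{m,J}))|\lesssim_r\T+\A .
\]
\end{Theorem}

\begin{proof}[Theorem~\ref{thm:dyadic} implies $\N\lesssim\T+\A$]
Assume $\A<\infty$, fix $\delta$, and let $\N_\delta$ be the norm for this truncation. On the support of $K_\delta$ we have $\rho\le2/\delta$ and $|x_0-x_j|\ge\delta/\sqrt m$ for some $j$. Apply \eqref{eq:A} to a tiling by cubes $Q_\nu$ of side $2/\delta$, with $f_\nu=|f_j|1_{Q_\nu}$ and $g_\nu=|f_0|1_{3Q_\nu}$. This shows that $\N_\delta<\infty$.

In the random grids of \cite{H1}, a cube fails to be good with probability $O(2^{-\varepsilon r})$, independently of its position. So the martingale projection $P_{\rm bad}$ onto the cubes that are not good satisfies $\mathbb E\|P_{\rm bad}f\|_{L^2}^2\lesssim2^{-\varepsilon r}\|f\|_{L^2}^2$. Interpolation with \eqref{eq:burk} gives $\mathbb E\|P_{\rm bad}f\|_i\lesssim2^{-cr}\|f\|_i$ for some $c>0$.

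Given bounded, compactly supported $f_0,\dots,f_m$ of norm one, we can therefore choose a grid with $\|P_{\rm bad}f_i\|_i\lesssim2^{-cr}$ for all $i$ and with a cube $Q_0$ containing all the supports. Remove from each $f_i$ the differences $\Delta_Jf_i$ with $J\subset Q_0$ not good. This changes $\Lambda$ by $O(2^{-cr}\N_\delta)$. By martingale convergence we may also assume that the functions are constant on the cubes of some generation.

Now telescope over the generations below $Q_0$. Then $\Lambda(f_0,\dots,f_m)$ is the sum of $\prod_i\av{f_i}_{Q_0}\Lambda(1_{Q_0},\dots,1_{Q_0})=O(\T)$ and
\[
\sum_{i=0}^m\sum_k\Lambda(E_{k+1}f_0,\dots,E_{k+1}f_{i-1},E_{k+1}f_i-E_kf_i,E_kf_{i+1},\dots,E_kf_m).
\]
The hypotheses are symmetric in the $m+1$ variables, and Theorem~\ref{thm:dyadic} will be proved for any choice of Lebesgue or Lorentz spaces $X_i=L^{p_i}$ or $L^{p_i,1}$. So it applies to each $i$, and $\N_\delta\le C_r(\T+\A)+C2^{-cr}\N_\delta$. Take $r$ large.
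\end{proof}

Until the end of Section~\ref{sec:suff} we keep the data of Theorem~\ref{thm:dyadic}, restrict the measures to $Q_0$, and let constants depend on $r$. Cubes now belong to the finite tree of dyadic subcubes of $Q_0$ down to the generation on which the functions are constant, and $J$ is always good. Let $\hJ$ be the smaller of $J^{(r)}$ and $Q_0$. For $R\supsetneq\hJ$, let $R_J$ be the child of $R$ containing $\hJ$, and set $R_J=\emptyset$ for $R=\hJ$.

Write $F_l(Q)=\av{f_l}_Q$. For a family $\mathcal S\ni Q_0$, let $S^-$ be the smallest member strictly containing $S\in\mathcal S$, and put $\partial_{\mathcal S}F_l(S)=F_l(S)-F_l(S^-)$, with $F_l(Q_0^-)=0$. We drop the subscript when $\mathcal S$ consists of all cubes. Let $D_{R,t}f$ be the sum of $\Delta_Qf$ over $Q\subset R$ with $\ell_Q>2^{-t}\ell_R$. By \eqref{eq:burk},
\begin{equation}\label{eq:incr}
\|\partial_{\mathcal S}F_l\|_l\lesssim1,\qquad\|(D_{R,t}f_l)_R\|_l\lesssim t .
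\end{equation}
The \emph{principal cubes} of $U\ge0$ are $Q_0$ and, recursively, the maximal subcubes on which the average of $U$ more than doubles. If $G$ is the smallest one containing $P$, then $\av U_P\le2\av U_G$. Moreover $\sum_G\av U_G^21_G\lesssim(MU)^2$.

\begin{Lemma}\label{lem:test}
Let $\|a_l\|_l\lesssim1$, and assign to each $J$ cubes $Q_l=Q_l(J)$ with $J\subset5Q_l$. Then $\sum_J|\xi_J(T(a_1(Q_1)1_{Q_1},\dots,a_m(Q_m)1_{Q_m}))|\lesssim\T$.
\end{Lemma}

\begin{proof}
Remove the absolute values by inserting signs, and add up the functions $\pm g_J$ that have the same tuple $(Q_l)$. Then use the Cauchy--Schwarz inequality in the tuple, \eqref{eq:test} and \eqref{eq:burk}.
\end{proof}

\subsection{Consequences of the Poisson condition}
Fix $j\in\{1,\dots,m\}$ and write $\sigma=\sigma_j$. For the other $l\in\{1,\dots,m\}$, fix $U_l\ge0$ with $\|U_l\|_l\lesssim1$. Put
\[
\Theta(x,\varsigma)=\int\frac{\prod_{l\ne j}U_l(y_l)\,d\sigma_l(y_l)}{(\varsigma+\sum_{l\ne j}|x-y_l|)^{d+1}},\qquad\Theta_P=\inf_{x\in P}\Theta(x,\ell_P).
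\]
The function $\Theta$ decreases in $\varsigma$, while $\varsigma^{d+1}\Theta$ increases. Also $\Theta(x,\varsigma)\simeq\Theta(x',\varsigma)$ if $|x-x'|\lesssim\varsigma$, and $\Theta_P$ increases as $P$ shrinks. Condition \eqref{eq:A} gives
\begin{equation}\label{eq:A2}
\sum_\nu\iint|x-y|\,\Theta(x,\ell_{Q_\nu}+|x-y|)\,g_\nu(x)f_\nu(y)\,dw(x)\,d\sigma(y)\lesssim\A\|(g_\nu)\|_0\|(f_\nu)\|_j
\end{equation}
if all $f_\nu$, or all $g_\nu$, are supported in the corresponding $Q_\nu$.

Let $\|\phi\|_J=\sup_J|\nabla\phi|+\ell_J\sup_J|\nabla^2\phi|$, and let $\e_J$ be the least constant with $|\xi_J(\phi)|\le\e_J\|\phi\|_J$ for all smooth $\phi$. Since $g_J$ has mean zero, we may expand $\phi$ at the point of $\overline J$ nearest to any given $y$. Hence, for every $y\in\bbR^n$,
\begin{align}
\e_J&\lesssim\int|g_J(x)|\min(|x-y|,\ell_J)\,dw(x),\label{eq:e1}\\
\e_J&\lesssim\Big|\int g_J(x)(x-y)\,dw(x)\Big|+\frac1{\ell_J}\int|g_J(x)||x-y|^2\,dw(x).\label{eq:e2}
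\end{align}
Suppose that $|\Phi(\by)|\le\varphi(y_j)\prod_{l\ne j}U_l(y_l)$. Suppose also that $\Phi$ vanishes on $S^m$ for some $S\supset\hJ$, or that $\Phi$ vanishes on $(2J)^m$ and $S=\hJ$. Then \eqref{eq:kernel} and \eqref{eq:good} give
\begin{equation}\label{eq:K}
|\xi_J(T\Phi)|\lesssim\e_J\,\Theta(c_J,\ell_J^\varepsilon\ell_S^{1-\varepsilon})\int\varphi\,d\sigma\lesssim\e_J\Big(\frac{\ell_S}{\ell_J}\Big)^\eta\Theta_S\int\varphi\,d\sigma .
\end{equation}

\begin{Lemma}\label{lem:far}
Let $s\ge0$. Let $\varphi_{R,t}\ge0$ be supported in $R^{(s)}$, with $\|(\varphi_{R,t})_R\|_j\lesssim1+t$. Then, writing $2^t=\ell_R/\ell_J$,
\[
\sum_J\e_J\sum_{R\supset\hJ}2^{t/2}\,\Theta_R\int_{R^{(s)}\setminus R_J}\varphi_{R,t}\,d\sigma\lesssim2^{s(d+1)}\A .
\]
\end{Lemma}

\begin{proof}
For $y\in R^{(s)}\setminus R_J$, \eqref{eq:good} and \eqref{eq:e1} give
\begin{equation}\label{eq:gain}
\e_J\Theta_R\lesssim2^{s(d+1)}2^{-(1-\varepsilon)t}\int|g_J(x)|\,|x-y|\,\Theta(x,\ell_R+|x-y|)\,dw(x).
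\end{equation}
This includes $R=\hJ$, where $t\le r$. For fixed $t$, apply \eqref{eq:A2} to the cubes $R$ and the functions $\varphi_{R,t}$ and $\sum_{J^{(t)}=R}|g_J|$. Use \eqref{eq:burk} and sum in $t$.
\end{proof}

To treat mass close to $J$, we follow the decay of $\sigma$. Let $\mathcal F$ consist of $Q_0$ and, recursively for $P\in\mathcal F$, the maximal $P'\subset P$ with $\sigma(P')\le\frac34\sigma(P)$; null cubes are discarded. For $\sigma(S)>0$, let $\pi S$ be the smallest member of $\mathcal F$ containing $S$, so that $\sigma(S)>\frac34\sigma(\pi S)$. For $P\in\mathcal F$ put
\[
\mathcal C(P)=\{S\subset P:\sigma(S)>\tfrac12\sigma(P)\}.
\]
This is a chain of consecutive cubes, and we call its smallest element $P^\flat$. Each cube lies in at most three of these chains.

For a sequence $a\ge0$, let $a^\sharp(P)=\max_{\pi S=P}a(S)$, and let $S_P$ attain the maximum. Since $1_P\le\frac43M1_{S_P}$, \eqref{eq:doob} gives
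\begin{equation}\label{eq:sharp}
\|a^\sharp\|_j\lesssim\|(a(S_P)1_{S_P})_{P\in\mathcal F}\|_j\le\|a\|_j .
\end{equation}

\begin{Lemma}\label{lem:chain}
For $P\in\mathcal F$ with $P\supset\hJ$, put
\[
\Gamma(P,J)=\sum_{R\in\mathcal C(P),\,R\supsetneq\hJ}\Big(\frac{\ell_R}{\ell_J}\Big)^{1/2}\sigma(R\setminus R_J)\Theta_R+1_{\{\hJ\in\mathcal C(P)\}}\,\sigma(P)\Theta_{\hJ}.
\]
If $a\ge0$ is a sequence on $\mathcal F$ with $\|a\|_j\lesssim1$, then $\sum_J\e_J\sum_Pa(P)\Gamma(P,J)\lesssim\A$.
\end{Lemma}

\begin{proof}
Let $R^+$ be the cube following $R$ in $\mathcal C(P)$, and $R^+=\emptyset$ if $R=P^\flat$. For fixed $P$, the sets $R\setminus R^+$ are disjoint. So the terms with $R_J=R^+$ or $R=P^\flat$ are covered by Lemma~\ref{lem:far}, with $s=0$ and $\varphi_R=\sum_{P:R\in\mathcal C(P)}a(P)1_{R\setminus R^+}$.

For the other terms of the sum over $R$, we have $P^\flat\subset R\setminus R_J$ and $\sigma(R)\le2\sigma(P^\flat)$. Integrate \eqref{eq:gain} over $y\in P^\flat$, and replace $\ell_R$ by the smaller number $\ell_{P^\flat}$ inside $\Theta$. Fix $t$. For each $P$, the cubes $J$ that occur are disjoint, and each $J$ occurs for at most three $P$. Apply \eqref{eq:A2} to the cubes $P^\flat$, the functions $a(P)1_{P^\flat}$, and the corresponding sums of $|g_J|$. Then sum in $t$.

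Finally let $\mathcal J_P=\{J:\hJ\in\mathcal C(P)\}$ and $y\in P^\flat$. If $x\in J\in\mathcal J_P$, then $\ell_{P^\flat}+|x-y|\lesssim\ell_J$, and so
\[
\Theta_{\hJ}\le\Theta(y,\ell_J)\lesssim\Theta(x,\ell_{P^\flat}+|x-y|).
\]
For $1\le k\le n$, let $\epsilon_J^k=\pm1$ be the sign of $\int g_J(x)x^k\,dw$, and put $g_P^k=\sum_{J\in\mathcal J_P}\epsilon_J^kg_J$. The numbers $\Theta(y,\ell_J)$ are monotone in $\ell_J$. Summation by parts over the cubes containing $x$ therefore gives
\[
\Big|\sum_{J\in\mathcal J_P}\Theta(y,\ell_J)\epsilon^k_Jg_J(x)\Big|\lesssim\Theta(x,\ell_{P^\flat}+|x-y|)\,Mg_P^k(x).
\]
The sum $\sum_{J\in\mathcal J_P}\Theta(y,\ell_J)|g_J(x)||x-y|/\ell_J$ has the same bound, because the ratios $|x-y|/\ell_J$ form a bounded geometric sequence. By \eqref{eq:e2},
\[
\sum_{J\in\mathcal J_P}\e_J\Theta_{\hJ}\lesssim\sum_{k=1}^n\int|x-y|\,\Theta(x,\ell_{P^\flat}+|x-y|)\,Mg_P^k(x)\,dw(x).
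\]
Multiply by $a(P)$, integrate over $y\in P^\flat$, and use \eqref{eq:A2}, \eqref{eq:doob} and \eqref{eq:burk}.
\end{proof}

The next lemma will let us change the cutoffs in all variables except $y_j$.

\begin{Lemma}\label{lem:cut}
Suppose that
\[
|\Phi_J(\by)|\lesssim\sum_{S\supset\hJ}A_J(S)\,1_S(y_j)\,1_{\{\by\notin S^m\}}\prod_{l\ne j}U_l(y_l),
\]
where one of the following holds.
\begin{itemize}
\item[(a)] $A_J=|\partial_{\mathcal S}F_j|1_{\mathcal S}$ for a fixed family $\mathcal S$.
\item[(b)] $A_J$ vanishes except at one cube $S$, depending on $J$, where it equals $a(S)$, and $\|a\|_j\lesssim1$.
\end{itemize}
Then $\sum_J|\xi_J(T\Phi_J)|\lesssim\A$.
\end{Lemma}

\begin{proof}
Let $S\supset\hJ$ and $P=\pi S$. We claim that $\sigma(S)\Theta(c_J,\ell_J^\varepsilon\ell_S^{1-\varepsilon})\lesssim\Gamma(P,J)$. This is clear if $\hJ\in\mathcal C(P)$. Otherwise consider the cubes $R\in\mathcal C(P)$ with $\hJ\subsetneq R\subset S$. The sets $R\setminus R_J$ have total mass at least $\frac34\sigma(P)-\frac12\sigma(P)$. Each such $R$ satisfies $\Theta(c_J,\ell_J^\varepsilon\ell_S^{1-\varepsilon})\lesssim(\ell_R/\ell_J)^\eta\Theta_R$. The claim follows.

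By \eqref{eq:K} and Lemma~\ref{lem:chain}, it remains to dominate $\sum_{\pi S=P}A_J(S)$ by a sequence of norm $O(1)$ that does not depend on $J$. In case (b), use $a^\sharp$. In case (a), the largest $S\in\mathcal S$ with $\pi S=P$ contributes at most $|\partial_{\mathcal S}F_j|^\sharp(P)$. The others contribute at most
\[
\sum_{\pi S=P,\,S\ne P}|\partial F_j(S)|\le\frac{4}{3\sigma(P)}\sum_{\pi S=P,\,S\ne P}\int_{S^{(1)}\setminus S}|\Delta_{S^{(1)}}f_j|\,d\sigma\lesssim\Big\langle M\sum_{\pi Q=P}\Delta_Qf_j\Big\rangle_P .
\]
Here we used that $\Delta_{S^{(1)}}f_j$ has mean zero and that the sets $S^{(1)}\setminus S$ are disjoint. Now apply \eqref{eq:burk}--\eqref{eq:doob}, \eqref{eq:incr} and \eqref{eq:sharp}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: The Sufficiency}\label{sec:suff}

\subsection{The finite dimensional case}
This subsection involves no measures. Let $\mathcal H$ be a finite family of dyadic cubes with a largest element. For $P_k\in\mathcal H$, list the members containing it as $P_0\supsetneq\dots\supsetneq P_k$, and regard the index as time. A quantity is \emph{known at time $k$} if it depends only on $P_k$. Each rule below uses at time $k$ only what is known then, so it defines a function on $\mathcal H$.

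Let $X$ be a real vector space of dimension $D$. Suppose that the following are known at time $k$: a norm $|\cdot|_k$ on $X$, a vector $v_k$, a real number $c_k$, an integer $\nu_k$ that is nondecreasing in $k$, and nonnegative numbers $\bar\gamma_k$, $\gamma_{k-1}$, $\varrho_{k-1}$. Put $\ell_k=\ell_{P_k}$ and $c_{-1}=0$. For a fixed constant $C_0$ and all $i<k$, assume
\begin{gather}
|v|_k\le|v|_i\le(\ell_i/\ell_k)^{C_0}|v|_k,\qquad|v_i-v_{i+1}|_{i+1}\le\varrho_i,\label{eq:H1}\\
\gamma_i\le C_0\bar\gamma_i,\qquad\bar\gamma_i\le C_0\sum_{i\le i'<k}\gamma_{i'}\quad\text{if }\nu_k\ge\nu_i+4.\label{eq:H2}
\end{gather}
These assumptions pass to quotient spaces with the quotient norms. The dual norms $\|\xi\|_k$ increase with $k$.

Call a pair $(k,\lambda)$ \emph{regular} if $0<\lambda\le\ell_k$ and $\varrho_i\le C_0(\ell_i/\lambda)^\eta\gamma_i$ for all $i<k$. For $b\ge0$, put
\[
\Pi(b)=\sum_{i<k}\Big(\frac{\ell_i}{\lambda}\Big)^{3\eta}b_i\gamma_i,\qquad[b]_k^2=\sum_\nu\max\{b_i^2:i\le k,\ \nu_i=\nu\},
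\]
where an empty maximum is zero. Constants in this subsection depend only on $D$ and $C_0$.

\begin{Proposition}\label{prop:finite}
There are functions $a,b\ge0$ on $\mathcal H$, and subfamilies $\mathcal S_0=\mathcal H,\mathcal S_1,\dots,\mathcal S_D$ containing $P_0$, such that for every $k$ we have $a_k\lesssim\max_{i\le k}|c_i|$ and
\begin{equation}\label{eq:cost}
\sum_{i\le k}a_i^2+[b]_k^2\lesssim\sum_{t=0}^D\ \sum_{S\in\mathcal S_t,\,S\supset P_k}|\partial_{\mathcal S_t}c(S)|^2,
\end{equation}
and such that for every regular $(k,\lambda)$ and every $\xi\in X^*$,
\begin{equation}\label{eq:finite}
\Big|\sum_{i\le k}(c_i-c_{i-1})\xi(v_i)\Big|\lesssim\max_{i\le k}a_i|\xi(v_i)|+\|\xi\|_k\Pi(b).
\end{equation}
\end{Proposition}

The proof divides time into consecutive intervals $I_1,I_2,\dots$, called blocks. The beginning of a block, and its height $h\ge0$, are known at its first time. We write $h_i$ for the height of the block containing $i$.

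To \emph{watch} a vector $Y$ from a time $s$ at which it is known, we put
\[
\Sigma_k=\sum_{s\le i<k}h_i\big(\varrho_i+(\ell_i/\ell_k)^\eta\gamma_i\big)
\]
and stop at the first time $e\ge s$ with $|Y|_e\le\Sigma_e$. The weights of the watch are
\[
\omega_i=\Big(1+\log_2^+\frac{|Y|_i}{h_i\bar\gamma_i}\Big)^{-1}\quad(s\le i<e).
\]
We set $\omega_i=0$ at other times, and also when $h_i\bar\gamma_i=0$.

\begin{Lemma}\label{lem:watch}
We have $[\omega1_I]_k\lesssim1$ for every block $I$ and every $k$. If $e\le k$ and $(k,\lambda)$ is regular, then $|Y|_e\le\Sigma_e\lesssim\Pi(h\omega)$.
\end{Lemma}

\begin{proof}
Consider the times in $I\cap[s,e)$ up to $k$. Let $k''$ be the last of them, and let $\nu^1<\dots<\nu^N$ be the values of $\nu$ at these times. Suppose $\nu_i=\nu^t$ with $t\le N-4$, and let $k'$ be the first such time with value $\nu^{t+4}$. Then $k''-k'\ge N-t-4$. By \eqref{eq:H2},
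\[
|Y|_i\ge|Y|_{k''}>\Sigma_{k''}\ge2^{\eta(N-t-4)}h_i\sum_{i\le i'<k'}\gamma_{i'}\gtrsim2^{\eta(N-t)}h_i\bar\gamma_i .
\]
Thus $\omega_i\lesssim(1+N-t)^{-1}$. This is also trivially true for $t>N-4$, and the first assertion follows.

For the second we may assume $\Sigma_e>0$. Choose $i\in[s,e)$ maximizing $(\ell_i/\lambda)^{2\eta}h_i\gamma_i$, and call the maximum $\mu$. Regularity and a geometric series give $\Sigma_e\lesssim\mu$. Hence
\[
|Y|_i\le(\ell_i/\lambda)^{C_0}|Y|_e\lesssim(\ell_i/\lambda)^{C_0+2\eta}h_i\bar\gamma_i .
\]
It follows that $\omega_i^{-1}\lesssim(\ell_i/\lambda)^\eta$, and so $\mu\lesssim\Pi(h\omega)$.
\end{proof}

We shall remove one dimension at a time, as follows. Given $Y\ne0$, $\xi\in X^*$ and a time $e$, choose $\vartheta\in X^*$ with $\vartheta(Y)=1$ and $\|\vartheta\|_e=1/|Y|_e$. Then $\xi'=\xi-\xi(Y)\vartheta$ is a functional on $X/\bbR Y$, and
\begin{equation}\label{eq:quot}
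\|\xi'\|_e\le2\|\xi\|_e,\qquad|\xi(v)-\xi'(v)|\le|\xi(Y)|\,|v|_e/|Y|_e .
\end{equation}

\begin{Lemma}\label{lem:sum}
Suppose that $x_t\in X$ is known at the first time $k$ of $I_{t+1}$ and satisfies $|x_t|_k\le2\sum_{i\in I_t}h_i\varrho_i$. Then there is $\tilde\omega\ge0$, with $[\tilde\omega1_I]_k\lesssim1$ for all blocks $I$ and all $k$, such that for regular $(k,\lambda)$ with $k\in I_N$,
\[
\Big|\sum_{t<N}\xi(x_t)\Big|\lesssim\max_{t<N}|\xi(x_t)|+\|\xi\|_k\Pi(h\tilde\omega).
\]
\end{Lemma}

\begin{proof}
We use induction on $D$, the case $D=0$ being trivial. Declare $I_1$ a leader. When a leader $I_{t_0}$ has ended, watch $Y=x_{t_0}$ from the first time of $I_{t_0+1}$. The block in which this watch stops is the next leader. While the watch runs, apply the induction hypothesis in $X/\bbR Y$ to the blocks after $I_{t_0}$. Let $\tilde\omega$ be the sum of the weights of the watches and those given by the induction hypothesis. Each block meets at most one of these watches, so $[\tilde\omega1_I]_k\lesssim1$.

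If a watch has stopped at a time $e\le k$ in $I_{t_1}$, then $\sum_{t_0\le t<t_1}|x_t|_e\le3\Sigma_e$. The watches occupy disjoint time intervals. By Lemma~\ref{lem:watch}, the total contribution of those that have stopped is $O(\|\xi\|_k\Pi(h\tilde\omega))$.

At most one watch is still running at time $k$, and for it $\sum_{t_0<t<N}|x_t|_k\le2|Y|_k$. Use \eqref{eq:quot} with $e=k$. On these vectors and on their sum, $\xi$ and $\xi'$ differ by at most $2|\xi(x_{t_0})|$. The induction hypothesis applied to $\xi'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Again we use induction on $D$, with $a=b=0$ for $D=0$. We keep a base value, initially $0$, and let $z_i$ be $c_i$ minus the current base. A block beginning at $s$ has height $h=|z_s|$, and during it we watch $Y=hv_s$, with weights $\omega$. The block ends at a time $e$ in one of two ways, whichever comes first.
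\begin{itemize}
\item It is \emph{completed} if the watch stops at $e$. From time $e+1$ on, the base is $c_e$.
\item It is \emph{interrupted} if the watch has not stopped by time $e$ and $|z_{e+1}|>2h$. The base is kept.
\end{itemize}
Thus $|z_i|\le2h$ within the block. For any time $e$ in the block, put
\[
y(e)=z_sv_s+\sum_{s<i\le e}(c_i-c_{i-1})v_i=\sum_{s\le i<e}z_i(v_i-v_{i+1})+z_ev_e .
\]
For an interrupted block ending at $e$, let
\[
x=y(e)-z_ev_{e+1}=\sum_{s\le i\le e}z_i(v_i-v_{i+1}).
\]
For a completed block, let $x=0$. Then $\sum_{i\le k}(c_i-c_{i-1})v_i$ is the sum of three parts: the vectors $x$ of the earlier blocks, the final values $y(e)$ of the earlier completed blocks, and $y(k)$ for the current block.

Lemma~\ref{lem:sum} applies to the vectors $x$ and gives $\tilde\omega$. On each block with $Y\ne0$, apply the induction hypothesis in $X/\bbR Y$ to the numbers $c_i-c_s$. This gives $a',b'$ with $a_i'\lesssim h$. A block with $Y=0$ has a single time, and there we take $a'=b'=0$. Define
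\[
a_i=h1_{\{i=s\}}+a_i',\qquad b_i=h\omega_i+h\tilde\omega_i+b_i' .
\]
Clearly $a_k\lesssim\max_{i\le k}|c_i|$.

Let $\mathcal S_1$ be the family of beginnings of blocks. For $t\ge1$, let $\mathcal S_{t+1}$ be the union of $\mathcal S_1$ and the families $\mathcal S_t$ obtained within the blocks. For the first block, and after a completed block, $h=|c_s-c_{s-1}|$. After an interrupted block beginning at $s'$, we have $|z_s|>2|z_{s'}|$, so $h\le2|c_s-c_{s'}|$. Together with Lemmas~\ref{lem:watch} and~\ref{lem:sum} and the induction hypothesis, this proves \eqref{eq:cost}.

Fix a regular pair $(k,\lambda)$ and $\xi\in X^*$, and let $\mathcal B$ be the right side of \eqref{eq:finite}. If the watch of a block stops at $e\le k$, then $|y(e)|_e\lesssim\Sigma_e$. By Lemma~\ref{lem:watch}, all these values together contribute $O(\mathcal B)$.

Suppose instead that the watch of a block has not stopped at a time $e\le k$ in that block. Then $h\sum_{s\le i<e}\varrho_i<|Y|_e$. Hence $h|v_i|_e\le2|Y|_e$ for $s\le i\le e$, and $|y(e)|_e\le6|Y|_e$. By \eqref{eq:quot} and the induction hypothesis,
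\[
|\xi(y(e))|\lesssim|\xi(Y)|+\max_{s\le i\le e}a_i'|\xi'(v_i)|+\|\xi\|_k\Pi(b)\lesssim\mathcal B,
\]
because $a_i'|\xi'(v_i)|\lesssim a_i'|\xi(v_i)|+|\xi(Y)|$ and $|\xi(Y)|\le a_s|\xi(v_s)|$. This covers the current block when its watch is still running. It also gives $|\xi(x)|\lesssim\mathcal B$ for each earlier interrupted block, since $|z_e|\le|z_{e+1}|\le a_{e+1}$. Lemma~\ref{lem:sum} now yields \eqref{eq:finite}.
\end{proof}

\subsection{The general case}
We prove Theorem~\ref{thm:dyadic}. For a cube $R$, put
\[
\tilde u_{l,R}=\sum_{S\supset R}\partial F_l(S)1_S,\qquad \tilde u_l=\tilde u_{l,\hJ}.
\]
Thus $\tilde u_l=F_l(R)$ on $R\setminus R_J$ for every $R\supset\hJ$. Both $|\tilde u_{l,R}|$ and $|u_{l,J}|$ are at most $Mf_l$.

\medskip\noindent\emph{Step 1. Replacing $u_{l,J}$ by $\tilde u_l$.}
Let $e_l=u_{l,J}-\tilde u_l$. On $R\setminus R_J$, with $\ell_R=2^t\ell_J$, this function equals $D_{R,t}f_l$ or $D_{R,t+1}f_l$. The difference of the two tensor products is the sum, over nonempty $L\subset\{1,\dots,m\}$, of
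\[
\prod_{l\in L}e_l(y_l)\prod_{l\notin L}\tilde u_l(y_l).
\]
Consider the part where $y_j\notin\hJ$ for some $j\in L$, and the part where all $y_j$, $j\in L$, lie in $\hJ$ but $\by\notin(2J)^m$. By \eqref{eq:K}, \eqref{eq:incr} and Lemma~\ref{lem:far}, these parts contribute $O(\A)$.

For the same reason we may make the following changes, at a cost $O(\A)$. We restrict $e_l$, $l\in L$, to $2J\cap\hJ$. We replace $\tilde u_l$, $l\notin L$, by $F_l(\hJ)1_{G_l}$, where $G_l$ is the smallest principal cube of $|f_l|$ containing $\hJ$. Now split $2J\cap\hJ$ into boundedly many cubes $Q$ of side $\ell_J/2$. Then $J\subset5Q$, and on $Q$ the constant $|e_l|$ is at most
\[
a_l(Q)=\sum_{0\le s\le r,\ Q^{(s)}\subset Q_0}|\partial F_l(Q^{(s)})|,\qquad\text{where }\|a_l\|_l\lesssim1 .
\]
Lemma~\ref{lem:test} bounds these terms by $C\T$. It remains to estimate $\sum_J|\xi_J(T(\tilde u_1,\dots,\tilde u_m))|$.

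\medskip\noindent\emph{Step 2. An induction over the variables.}
For $0\le k\le m$ and $P\supset\hJ$, put
\[
Z_k(P)=\xi_J\big(T(1_P,\dots,1_P,1_P\tilde u_{k+1},\dots,1_P\tilde u_m)\big).
\]
For $k\ge1$, call a sequence $\mu\ge0$ \emph{$k$-admissible} if, for some $i\le k$,
\[
\mu(P)=a(P)\prod_{l\le k,\,l\ne i}\av{V_l}_P,\qquad\|a\|_i\lesssim1,\quad V_l\ge0,\quad\|V_l\|_l\lesssim1 .
\]
The only $0$-admissible sequence is the indicator of $\{Q_0\}$. We claim that for every $k$-admissible $\mu$ and every choice of cubes $P=P(J)\supset\hJ$,
\begin{equation}\label{eq:claim}
\sum_J\mu(P)|Z_k(P)|\lesssim\T+\A .
\end{equation}
The case $k=0$ proves the theorem.

Let $k=m$. For $l\ne i$, let $G_l$ be the smallest principal cube of $V_l$ containing $P$. Bound $\av{V_l}_P$ by $2\av{V_l}_{G_l}$, and replace $1_P$ by $1_{G_l}$ in the $l$-th variable. Since $\av{V_l}_{G_l}1_{G_l}\le MV_l$, Lemma~\ref{lem:cut}(b) controls the error. Lemma~\ref{lem:test} controls the main term.

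Now let $k<m$, put $j=k+1$, and assume \eqref{eq:claim} for $j$. Write $\sigma=\sigma_j$, $F=F_j$ and $Z=Z_j$. With $V_i=(\sum_Qa(Q)^21_Q)^{1/2}$, we have
\[
\mu(P)\le W(P):=\prod_{l\le k}\av{V_l}_P
\]
whenever $Z_k(P)\ne0$; for $k=0$ we put $W=1$. We form $\Theta$ with $U_l=MV_l$ for $l<j$ and $U_l=Mf_l$ for $l>j$.

Expand $1_P\tilde u_j=F(P)1_P+\sum_{\hJ\subset S\subsetneq P}\partial F(S)1_S$. In the term indexed by $S$, cut the other variables down to $S$. By Lemma~\ref{lem:cut}(a), we may thus replace $Z_k(P)$ in \eqref{eq:claim} by
\begin{equation}\label{eq:model}
F(P)Z(P)+\sum_{\hJ\subset S\subsetneq P}\partial F(S)Z(S)=\sum_{\hJ\subsetneq R\subset P}F(R)\big(Z(R)-Z(R_J)\big)+F(\hJ)Z(\hJ).
\end{equation}

\medskip\noindent\emph{Step 3. Removing the cubes of small mass.}
We may assume $\sigma(Q_0)>0$. Call $S$ \emph{heavy} if $\sigma(R)\le(\ell_R/\ell_S)^\beta\sigma(S)$ for all $R\supset S$, and let $\mathcal H$ be the family of heavy cubes. Let $\tau R$ be the smallest heavy cube containing $R$. If $\tau=\tau R$ and $\ell_\tau=2^s\ell_R$, then
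\begin{equation}\label{eq:light}
\sigma(R)\le2^{-\beta s}\sigma(\tau).
\end{equation}
Put $B(R)=F(R)-F(\tau R)$ and $B^*(R)=\max\{|B(S)|:R\subset S\subset\tau R\}$. By Jensen's inequality,
\[
B^*(R)\sigma(R)^{1/p_*}\le o_s(\tau)\sigma(\tau)^{1/p_*},\qquad o_s(\tau):=\av{|D_{\tau,s}f_j|^{p_*}}_\tau^{1/p_*}.
\]
By \eqref{eq:doob} and \eqref{eq:incr}, $\|o_s\|_j\lesssim s$. Let $R\supsetneq\hJ$ and $s\ge1$. Then $\tau_J$ is not heavy, so $\sigma(\tau)\le2\sigma(\tau\setminus\tau_J)$. Since $\Theta_R\lesssim2^{s(d+1)}\Theta_\tau$ and $\beta/p_*'=d+2$, we get from \eqref{eq:light}
\[
B^*(R)\sigma(R)\Theta_R\lesssim2^{-s}o_s(\tau)\sigma(\tau\setminus\tau_J)\Theta_\tau .
\]
For $\hJ\subsetneq R\subset P$, \eqref{eq:K} gives $\mu(P)|Z(R)-Z(R_J)|\lesssim\e_J(\ell_R/\ell_J)^\eta\sigma(R)\Theta_R$. Applying Lemma~\ref{lem:far} for each $s$ and summing, we obtain
\begin{equation}\label{eq:lightsum}
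\sum_J\mu(P)\sum_{\hJ\subsetneq R\subset P}B^*(R)|Z(R)-Z(R_J)|\lesssim\A .
\end{equation}

Let $\mathcal E$ contain all heavy cubes and, recursively for $E\in\mathcal E$, the maximal $E'\subset E$ with $\tau E'=\tau E$ and $|B(E')|>2|B(E)|$. Then $|B(E)|\le2|\partial_{\mathcal E}F(E)|$ on $\mathcal E$. If $E$ is the smallest member containing $\hJ$, then $|B(\hJ)|\le2|B(E)|$. Also $|B(E)|\le B^*(R)$ for $\hJ\subset R\subset E$. By \eqref{eq:lightsum}, we may therefore bound $\mu(P)|B(\hJ)Z(\hJ)|$ by $2\mu(P)|B(E)||Z(E\cap P)|$, up to a total error $O(\A)$.

If $E\subset P$, the coefficient $\mu(P)|B(E)|$ is at most $2|\partial_{\mathcal E}F(E)|\prod_{l\le k}\av{MV_l}_E$. If $P\subsetneq E$, it is at most $2\mu(P)\av{Mf_j}_P$. Both sequences are $j$-admissible, so the induction hypothesis applies.

Hence $F$ may be replaced by $F\circ\tau$ in \eqref{eq:model}. The term $F(\tau P)Z(P)$ is again covered by the induction hypothesis. We are left with
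\begin{equation}\label{eq:heavy}
\sum_J\mu(P)\Big|\sum_{S\in\mathcal H,\ \hJ\subset S\subsetneq P}\partial_{\mathcal H}F(S)Z(S)\Big| .
\end{equation}

\medskip\noindent\emph{Step 4. Freezing the other variables.}
Let $\mathcal G$ consist of $Q_0$ and, recursively, the maximal subcubes on which $W$ more than doubles. Let $G(S)$ be the smallest member containing $S$. Split $\mathcal H$ into the maximal subtrees on which $G(S)$ is constant.

If $G$ lies $t$ generations of $\mathcal G$ below $G(P)$, then $\mu(P)\le2^{1-t}W(G)$. The part of the inner sum in \eqref{eq:heavy} with $G(S)=G$ is a difference of two sums over initial segments of one subtree. Summing the geometric series in $t$, we see that it suffices to bound
\begin{equation}\label{eq:run}
\sum_J\Big|\sum_{i=0}^N(c_i-c_{i-1})W(G)Z(P_i)\Big| .
\end{equation}
Here $P_0\supsetneq\dots\supsetneq P_N\supset\hJ$ is an initial segment of one of the subtrees, chosen for each $J$. We have put $G=G(P_0)$, $c_{-1}=0$ and $c_i=F(P_i)-F(P_0^-)$, with the predecessor taken in $\mathcal H$.

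For $R\subsetneq P_0$ and $y_j=y\in R^{(1)}\setminus R$, define
\[
\mathsf k(x,y)=W(G)\int K_\delta(x,\by)\prod_{l<j}1_G(y_l)\prod_{l>j}\tilde u_{l,R}(y_l)\prod_{l\ne j}d\sigma_l(y_l).
\]
As $R$ runs through $P_i$ and its ancestors, this defines $\mathsf k(x,y)$ for $y\in P_0\setminus P_i$ in a way that depends on $P_i$ but not on $J$. For $s\ge1$,
\begin{equation}\label{eq:frozen}
|\nabla_x^s\mathsf k(x,y)|\lesssim_s|x-y|^{1-s}\,\Theta(x,|x-y|).
\end{equation}
Put
\begin{align*}
\tilde H_i&=W(G)\,\xi_J\big(T(1_G,\dots,1_G,1_{P_i},\tilde u_{j+1},\dots,\tilde u_m)\big),\\
H_i&=\tilde H_N+\xi_J\Big(\int_{P_i\setminus P_N}\mathsf k(\cdot,y)\,d\sigma(y)\Big).
\end{align*}
We claim that, whenever $a\ge0$ and $\|a\|_j\lesssim1$,
\begin{equation}\label{eq:freeze}
\begin{split}
&\sum_J\Big|\sum_i(c_i-c_{i-1})\big(W(G)Z(P_i)-H_i\big)\Big|\\
&\qquad+\sum_J\max_ia(P_i)\big|W(G)Z(P_i)-H_i\big|\lesssim\A .
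\end{split}
\end{equation}
With $\tilde H_i$ in place of $H_i$, this is Lemma~\ref{lem:cut} in the variable $j$. Next, for $y_j\in R^{(1)}\setminus R$ and $l>j$, we have
\[
|\tilde u_l-\tilde u_{l,R}|(y_l)\le\sum_{S\supset\hJ}|\partial F_l(S)|1_S(y_l)1_{S^c}(y_j).
\]
So $\tilde H_i-H_i=\xi_J(T(1_{P_i}(y_j)\Psi))$, where $\Psi$ does not depend on $i$ and
\[
|\Psi(\by)|\le\sum_{l>j}\sum_{S\supset\hJ}|\partial F_l(S)|1_S(y_l)1_{S^c}(y_j)\prod_{l'\ne j,l}U_{l'}(y_{l'}).
\]
Moreover $|\sum_i(c_i-c_{i-1})1_{P_i}|\le2Mf_j$ and $a(P_i)1_{P_i}\le(\sum_Qa(Q)^21_Q)^{1/2}$. Lemma~\ref{lem:cut}(a) in the variables $l>j$ completes the proof of \eqref{eq:freeze}.

\medskip\noindent\emph{Step 5. Passing to polynomials.}
Let $\mathsf p_i$ be the Taylor polynomial of degree $\kappa-1$, at the center of $P_i$, of $\int_{P_0\setminus3P_i}\mathsf k(\cdot,y)\,d\sigma(y)$. Let $X$ be the direct sum of $\bbR$ and the space of polynomials of degree less than $\kappa$ modulo constants. On each subtree we apply Proposition~\ref{prop:finite} with
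\begin{gather*}
|(t,\mathsf p)|_i=\Omega|t|+\sup_{P_i}|\nabla\mathsf p|,\qquad v_i=(1,-\mathsf p_i),\qquad\varrho_i=|v_i-v_{i+1}|_{i+1},\\
\bar\gamma_i=\sigma(P_i)\Theta_{P_i},\qquad\gamma_i=\sigma(P_i\setminus P_{i+1})\Theta_{P_i}+\gamma^{\rm o}(P_i),
\end{gather*}
where $\nu_i$ is the generation of $\pi P_i$ in $\mathcal F$ and
\[
\gamma^{\rm o}(S)=\Theta_S\sum_{s\ge1}2^{-\beta_1s}\sigma(S^{(s)}\setminus S).
\]
The functional attached to $J$ is $\xi(t,\mathsf p)=tH_0+\xi_J(\mathsf p)$. There are finitely many $J$, and $H_0=0$ if $\e_J=0$. So we can fix $\Omega$ so large that $|H_0|\le\Omega\e_J$ for all $J$. Then $\|\xi\|_N\lesssim\e_J$.

Condition \eqref{eq:H1} holds, independently of $\Omega$, by the equivalence of norms on polynomials. Since $P_i$ is heavy, $\gamma_i\lesssim\bar\gamma_i$. If $\nu_{i''}\ge\nu_i+4$, then $\sigma(P_{i''})\le(\frac34)^3\sigma(P_i)\le\frac12\sigma(P_i)$. As $\Theta_{P_{i'}}$ increases with $i'$, we obtain $\sum_{i\le i'<i''}\gamma_{i'}\ge\frac12\bar\gamma_i$. So \eqref{eq:H2} holds.

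Next we show that
\begin{equation}\label{eq:taylor}
|H_i-\xi(v_i)|\lesssim\e_J\Big(\frac{\ell_i}{\ell_J}\Big)^\eta\gamma^{\rm o}(P_i)\quad(i\le N),\qquad\varrho_i\lesssim\Big(\frac{\ell_i}{\ell_J}\Big)^\eta\gamma_i\quad(i<N).
\end{equation}
Put $\psi(y)=\min(1,\ell_i/|y-c_J|)^{\kappa-1}\,\Theta(c_J,|y-c_J|)$. We have
\[
H_i-\xi(v_i)=\xi_J\Big(\mathsf p_i-\int_{P_0\setminus P_i}\mathsf k(\cdot,y)\,d\sigma(y)\Big).
\]
Use \eqref{eq:frozen} directly for $y\in3P_i$, and together with Taylor's formula for $y\notin3P_i$. This bounds the last expression by $C\e_J\int_{P_i^c}\psi\,d\sigma$. The difference $\mathsf p_{i+1}-\mathsf p_i$ consists of two Taylor remainders and the integral over $3P_i\setminus3P_{i+1}$. The same estimates on $P_{i+1}$ give $\varrho_i\lesssim\int_{P_{i+1}^c}\psi\,d\sigma$.

If $y\in P_i^{(s)}\setminus P_i^{(s-1)}$, then \eqref{eq:good} gives $|y-c_J|\gtrsim2^{(1-\varepsilon)s}\ell_i(\ell_J/\ell_i)^\varepsilon$. Hence
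\[
\psi(y)\lesssim\Big(\frac{\ell_i}{\ell_J}\Big)^{\varepsilon(\kappa+d)}2^{-(1-\varepsilon)(\kappa-1)s}\Theta_{P_i}\le\Big(\frac{\ell_i}{\ell_J}\Big)^\eta2^{-\beta_1s}\Theta_{P_i}.
\]
This controls $\int_{P_i^c}\psi\,d\sigma$. If $y\in R\setminus R_J$ with $P_{i+1}\subsetneq R\subset P_i$, then $\psi(y)\lesssim(\ell_i/\ell_J)^\eta\Theta_R$. This finishes the proof of \eqref{eq:taylor} when $P_{i+1}$ is a child of $P_i$. Otherwise \eqref{eq:light} gives
\[
\sum_{P_{i+1}\subsetneq R\subset P_i}\sigma(R)\Theta_R\lesssim\sigma(P_i)\Theta_{P_i}\le2\sigma(P_i\setminus P_{i+1})\Theta_{P_i},
\]
and \eqref{eq:taylor} follows again. In particular, $(N,\ell_J)$ is regular.

\medskip\noindent\emph{Step 6. Conclusion.}
The functions supplied by Proposition~\ref{prop:finite} on the different subtrees combine into functions on $\mathcal H$, which we denote by $a$ and $b$. Add the inequalities \eqref{eq:cost} over the subtrees met by a given point. The right side is then bounded by a fixed number of sums $\sum_{S\in\mathcal S}|\partial_{\mathcal S}F(S)|^21_S$. By \eqref{eq:incr} and the first inequality in \eqref{eq:sharp},
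\[
\|a\|_j+\|b^\sharp\|_j\lesssim1 .
\]
Put $b_*=a+b+|\partial_{\mathcal H}F|$ on $\mathcal H$, so that $\|b_*^\sharp\|_j\lesssim1$. Note that $\sigma(P_i\setminus P_{i+1})\le2\sigma(P_i\setminus(P_i)_J)$ by \eqref{eq:light}. Combining \eqref{eq:freeze}, \eqref{eq:taylor} and \eqref{eq:finite}, we bound \eqref{eq:run} by a constant times
\begin{align*}
\A&+\sum_J\max_ia(P_i)W(G)|Z(P_i)|\\
&+\sum_J\e_J\sum_{S\in\mathcal H,\,S\supsetneq\hJ}\Big(\frac{\ell_S}{\ell_J}\Big)^{1/2}b_*(S)\,\sigma(S\setminus S_J)\Theta_S\\
&+\sum_J\e_J\sum_{S\in\mathcal H,\,S\supset\hJ}\Big(\frac{\ell_S}{\ell_J}\Big)^{1/2}b_*(S)\,\gamma^{\rm o}(S).
\end{align*}
Since $W(G)\le\prod_{l\le k}\av{MV_l}_{P_i}$ whenever $Z(P_i)\ne0$, the first sum is $O(\T+\A)$ by the induction hypothesis. Since $S\in\mathcal C(\pi S)$, the second is $O(\A)$ by Lemma~\ref{lem:chain}, applied to $b_*^\sharp$.

For the third, fix $s\ge1$ and let $\varphi_S=b_*(S)1_{S^{(s)}\setminus S}$. The heavy cubes $S$ with a given $\pi S=Q$ are nested. So their sets $S^{(s)}\setminus S$ overlap at most $s$ times. On these sets $M1_Q\ge2^{-\beta s}$, because $S$ is heavy. By \eqref{eq:doob}, $\|(\varphi_S)\|_j\lesssim s2^{\beta s}$. Lemma~\ref{lem:far} now bounds the third sum by
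\[
C\A\sum_{s\ge1}s\,2^{(\beta+d+1-\beta_1)s}\lesssim\A .
\]
This proves \eqref{eq:claim} for $k$. Theorem~\ref{thm:dyadic} follows, and with it the upper bound in Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:main}: The Necessity}\label{sec:nec}

The bound $\T\lesssim\N$ is the multilinear Marcinkiewicz--Zygmund argument; compare \cite{GM}. Take independent signs $\epsilon_{l,Q}$. By Khintchine's inequality in each variable, the square function in \eqref{eq:test} is pointwise at most
\[
C\,\mathbb E\Big|T_i\Big(\Big(\sum_Q\epsilon_{l,Q}a_l(Q)1_Q\Big)_{l\ne i}\Big)\Big| .
\]
Take the norm in $X_i'$, and use independence and \eqref{eq:khin}.

We now prove $\A\lesssim\N$ for $\mathcal R_\alpha$. Fix the data of \eqref{eq:A} and a coordinate $k$. The kernel $(x_i^k-x_j^k)/\rho^{d+1}$ is a component of the Riesz kernel up to sign, or a difference of two components. Let $\Lambda$ be its truncated form. For real numbers $t_\nu$, put $g_\nu^+=g_\nu1_{\{x^k\ge t_\nu\}}$ and $f_\nu^-=f_\nu1_{\{x^k\le t_\nu\}}$. With the entries in the appropriate positions, \eqref{eq:khin} gives
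\begin{align*}
\sum_\nu\Lambda(g_\nu^+,f_\nu^-,(U_l))&=\mathbb E\,\Lambda\Big(\sum_\nu\epsilon_\nu g_\nu^+,\sum_\nu\epsilon_\nu f_\nu^-,(U_l)\Big)\\
&\lesssim\N\|(g_\nu)\|_i\|(f_\nu)\|_j\prod_{l\ne i,j}\|U_l\|_l .
\end{align*}
The integrands on the left are nonnegative. So we may let $\delta\to0$ and then enlarge $\rho$ to $\ell_{Q_\nu}+\rho$. The same argument works with the half spaces exchanged. We have thus proved \eqref{eq:A}, with constant $C\N$, when $|x_i-x_j|$ is replaced by
\[
|x_i^k-x_j^k|\,1_{\{t_\nu\text{ lies between }x_i^k\text{ and }x_j^k\}},
\]
endpoints included.

For $x_j\in Q_\nu$, the denominator $\ell_{Q_\nu}+\rho$ is comparable to a quantity independent of $x_j$. It therefore suffices to prove the following. If $\mu$ is a compactly supported probability measure on $\bbR$, with a median $t_1$ and mean $t_2$, then for every $z\in\bbR$,
\begin{equation}\label{eq:median}
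\int|z-y|\,d\mu(y)\le2\sum_{s=1,2}\int_{\{y:\ t_s\text{ lies between }y\text{ and }z\}}|z-y|\,d\mu(y).
\end{equation}
Indeed, we then apply this to the normalized $k$-th marginal of $f_\nu\,d\sigma_j$ and sum over $k$.

In \eqref{eq:median}, the first integral on the right is at least $\frac12|z-t_1|$. The second is at least $\frac12\int|y-t_2|\,d\mu$, which is at least $\frac12\int|y-t_1|\,d\mu$ because $t_1$ is a median. The triangle inequality gives \eqref{eq:median}. The proof of Theorem~\ref{thm:main} is complete.\qed

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Here $d=2$ and all three spaces are $L^3$. Let $\lambda_0=1$, $\lambda_k=2^{-5k}\lambda_{k-1}^2$ and $m_k=2^{k/2}\lambda_k^{3/2}$. Starting from $[0,1]$, construct a Cantor set in which each interval $I$ of generation $k$ has length $\lambda_k$ and has its two children $I_\pm$ at its ends. Let $\sigma_2$ be the measure on this set with $\sigma_2(I)=2^{-k}$. For each $I$ of generation $k$, let $w$ have mass $m_k$ at $c_I$, and let $\sigma_1$ have mass $m_k$ at $c_I'=c_I+\lambda_{k+1}$.

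Take $f_0,f_1,f_2$ of norm one. Put $a_I=m_k^{1/3}|f_0(c_I)|$ and $b_I=m_k^{1/3}|f_1(c_I')|$, so that $a$ and $b$ are unit vectors in $\ell^3$. Suppose the atoms $x_0,x_1$ belong to different intervals, the later of which has generation $k$. Then $\rho\gtrsim\lambda_{k-1}$. All such terms contribute to $\Lambda$ at most $C\sum_{k\ge1}4^km_k^{2/3}\lambda_{k-1}^{-2}\lesssim1$.

Now let $x_0=c_I$ and $x_1=c_I'$. For $x_2$ in the Cantor set and outside $I$, the kernel is $O(\lambda_{k-1}^{-2})$. For $x_2\in I_\pm$, it differs by $O(\lambda_{k+1}\lambda_k^{-3})$ from its value at $(c_I,c_I,c_I\pm\lambda_k/2)$. These two values are opposite and of size $O(\lambda_k^{-2})$. Since $m_k^{4/3}=2^{2k/3}\lambda_k^2$, the errors have a bounded sum, and
\[
|\Lambda(f_0,f_1,f_2)|\lesssim1+\sum_Ia_Ib_I\,2^{-k/3}\big|\av{f_2}_{I_+}-\av{f_2}_{I_-}\big| .
\]
Burkholder's inequality gives $\sum_I2^{-k}|\av{f_2}_{I_+}-\av{f_2}_{I_-}|^3\lesssim1$. By H\"older's inequality, \eqref{eq:strong} holds.

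In the modified \eqref{eq:A}, use the intervals $I$ of generations $k<L$, with $U_2=1_{[0,1]}$ and
\[
g_I=(2^km_k)^{-1/3}1_{\{c_I\}},\qquad f_I=(2^km_k)^{-1/3}1_{\{c_I'\}} .
\]
Each term on the left is at least $c\,2^{-2k/3}m_k^{4/3}\lambda_k^{-2}2^{-k}=c\,2^{-k}$, so the sum is at least $cL$. The product of the norms on the right is $L^{2/3}$. Letting $L\to\infty$ finishes the proof.
\end{proof}

\end{document}
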